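\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\pa}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\e}{\epsilon}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\step}[1]{\medskip\noindent{\bf step #1}}

\title[Classification of type II rates]{Classification of type II blow up rates for the energy supercritical NLS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
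We consider the focusing equation $i\pa_tu+\Delta u+u|u|^{p-1}=0$ in dimension $d\geq 11$, with an odd power above the Joseph--Lundgren exponent. Merle, Rapha\"el and Rodnianski constructed smooth solutions which concentrate the ground state at the speeds $\la(t)\sim c(T-t)^{\ell/\alpha}$, $\ell\in\N$, and expected these speeds to govern smooth blow up near the ground state. We prove such a classification, with no symmetry assumption. If a smooth solution concentrates the ground state at a fixed point and $\|u(t)\|_{L^\infty}$ is comparable to a monotone function, then the speed is either one of these or faster than every power of $T-t$. The speeds with $\ell\leq (d-18)/4$ are classified without any monotonicity, in a fixed neighborhood of the ground state. The proof uses no approximate profile and no modulation equations. It rests on a scale invariant smoothing estimate for the linearized flow, which shows that $\la^\alpha$ is locally close to a polynomial in time.
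\end{abstract}

\maketitle

\section{Introduction}

\subsection{The NLS problem}
We study the singularities of
\begin{equation}\label{nls}
i\pa_tu+\Delta u+F(u)=0,\qquad F(u)=u|u|^{p-1},\qquad x\in\R^d,
\end{equation}
where $p\geq3$ is an odd integer. The Cauchy problem is locally well posed in $H^s$ for $s>d/2$, the mass $\|u\|_{L^2}^2$ is conserved, and a solution can be continued as long as it stays bounded. Let
$$\sigma=\frac2{p-1},\qquad s_c=\frac d2-\sigma .$$
The scaling $u\mapsto\la^{-\sigma}u(t/\la^2,x/\la)$ preserves \eqref{nls} and the $\dot H^{s_c}$ norm. We are in the energy supercritical case $s_c>1$. The size of a singularity forming at time $T$ is measured by
\begin{equation}\label{deflambda}
\la(t)=\|u(t)\|_{L^\infty}^{-1/\sigma}.
\end{equation}
Blow up is of type I if $\la(t)\gtrsim\sqrt{T-t}$, and of type II otherwise.

\subsection{Type II blow up for the heat equation}
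For $\pa_tu=\Delta u+u^p$, radial type II solutions exist when
$$d\geq11,\qquad p>p_{JL}=1+\frac4{d-4-2\sqrt{d-1}} .$$
They were found by Herrero and Vel\'azquez \cite{HV}, see also \cite{Miz1}, and their speeds form a discrete sequence. Matano \cite{Mat} and Mizoguchi \cite{Miz2,Miz3} proved the converse for suitable classes of radial solutions: no other type II speed occurs. These proofs, like the general theory of Matano and Merle \cite{MM}, count intersections between solutions. They thus depend on radial symmetry and on the parabolic maximum principle.

\subsection{Dispersive blow up problems}
Merle, Rapha\"el and Rodnianski \cite{MRR} constructed smooth solutions of \eqref{nls} with the same sequence of speeds, and Collot \cite{Col} treated the wave equation. In the fifth comment on their main theorem, the authors of \cite{MRR} state the expectation that these speeds are the basis of a classification of smooth type II blow up near the ground state. Smoothness must play a role, since X.~Li \cite{Li} has constructed solutions of \eqref{nls} of limited regularity with a continuum of speeds.

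The dispersive classification results that we know of concern critical equations. Those for the mass critical NLS \cite{MR} and gKdV \cite{MMR} single out one or two regimes. The closest work to ours is that of Jeong, Kim, Kim and Kwon \cite{JKKK} on the Calogero--Moser derivative NLS. They show that a smooth single bubble has either a quantized or a superpolynomial speed, using the hierarchy of conservation laws of that integrable model. We follow their formulation of the alternative. For \eqref{nls}, all the conserved quantities lie below scaling.

\subsection{Super critical numerology}
Let $Q$ be the radial solution of $\Delta Q+Q^p=0$ with $Q(0)=1$. Let $Q_\la(x)=\la^{-\sigma}Q(x/\la)$, $r=|x|$, $\Lambda=\sigma+x\cdot\nabla$, and let
$$R=c_\infty r^{-\sigma},\qquad c_\infty^{p-1}=\sigma(d-2-\sigma)$$
be the singular stationary solution. We set
\begin{equation}\label{numerology}
\begin{gathered}
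n=\frac{d-2}2,\qquad \mu=s_c-1=\sqrt{n^2-c_\infty^{p-1}},\qquad \nu=\sqrt{n^2-pc_\infty^{p-1}},\\
\alpha=\mu-\nu,\qquad m=\frac\mu\alpha .
\end{gathered}
\end{equation}
For $p>p_{JL}$ we have $\nu>0$, and
\begin{equation}\label{product}
\mu^2-\nu^2=\alpha(2\mu-\alpha)=4\mu+2\sigma,
\end{equation}
so $\alpha>2$. We use the following facts from \cite{GNW}, see also \cite[Lemma 2.1]{MRR}: $0<Q<R$, $Q'<0$ for $r>0$, $\Lambda Q>0$, and for some $\kappa>0$ and $0<g\leq1$,
\begin{equation}\label{tail}
Q/R=1-\kappa r^{-\alpha}+O(r^{-\alpha-g})\quad\mbox{as }r\to\infty .
\end{equation}
Throughout the paper we assume
\begin{equation}\label{standing}
d\geq11,\qquad p>p_{JL}\mbox{ odd},\qquad \frac\alpha2\notin\N .
\end{equation}
The last condition is also made in \cite{MRR}. It only removes $(d,p)=(11,7)$ and $(13,3)$.

\subsection{Statement of the result}

\begin{definition}\label{deftube}
A solution on $[0,T)$, $T<\infty$, \emph{blows up in the $\delta$-tube} if $\la(t)\to0$ as $t\uparrow T$, and there are $r_0>0$ and a real function $\theta(t)$ such that for $t$ close to $T$,
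\begin{equation}\label{tube}
|u(t,x)-e^{i\theta(t)}Q_{\la(t)}(x)|\leq\delta\,Q_{\la(t)}(x)\quad\mbox{for }|x|\leq r_0,
\end{equation}
and $u$ is uniformly bounded on $|x|\geq r_0$. It is a \emph{single bubble} if this holds for every $\delta>0$. Its \emph{rebound factor} is
$$\mathcal B(u)=\limsup_{t\uparrow T}\ \sup_{t\leq t'<T}\frac{\la(t')}{\la(t)}\in[1,+\infty].$$
\end{definition}

The factor $\mathcal B(u)$ is finite exactly when $\|u(t)\|_{L^\infty}$ is comparable to a monotone function near $T$.

\begin{theorem}[Classification of smooth single bubbles]\label{thmmain}
Assume \eqref{standing}, and let $u\in\mathcal C([0,T),H^\infty(\R^d))$ be a single bubble solution of \eqref{nls}. Then at least one of the following holds.

\smallskip
\noindent{\em (i) Quantized speed:} there are an integer $\ell>\alpha/2$ and $c>0$ such that
$$\la(t)=(c+o(1))(T-t)^{\ell/\alpha}\quad\mbox{as }t\uparrow T.$$

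\noindent{\em (ii) Flat speed:} $\la(t)=O((T-t)^N)$ for every $N$.

\smallskip
\noindent{\em (iii) Unbounded rebounds:} $\mathcal B(u)=+\infty$. In this case $\la(t)^\alpha=O((T-t)^{L+1/2})$ for every integer $L\geq 1$ with $4L+18\leq d$.
\end{theorem}

This is a consequence of a statement in a fixed neighborhood and at finite regularity.

\begin{theorem}[Classification near the ground state]\label{thmtube}
Assume \eqref{standing}, and let $L\in\N^*$, $B>1$. There exist $\delta>0$ and $s_+\in\N$, depending on $(d,p,L,B)$, with the following property. Let $u\in\mathcal C([0,T),H^{s_+})$ be a solution of \eqref{nls} which blows up in the $\delta$-tube, and assume one of the two conditions
$$\mbox{\rm (H1)}\quad\mathcal B(u)<B,\qquad\qquad\mbox{\rm (H2)}\quad d\geq4L+18 .$$
Then either $\la(t)^\alpha=O((T-t)^{L+1/2})$, or there are an integer $\ell$ with $\alpha/2<\ell\leq L$ and $c,\e>0$ such that:

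\smallskip
\noindent{\em (i) Blow up speed:}
\begin{equation}\label{law}
\la(t)=c\,(T-t)^{\ell/\alpha}\big(1+O((T-t)^\e)\big).
\end{equation}
\noindent{\em (ii) Convergence of the core:} there are $\vartheta(t)\in\R$ and $|\xi(t)|\leq\la(t)$ such that
\begin{equation}\label{core}
u(t,x)=e^{i\vartheta(t)}Q_{\la(t)}(x-\xi(t))\big(1+O((T-t)^\e)\big)\quad\mbox{for }|x|\leq\la(t)(T-t)^{-\e}.
\end{equation}
Under {\rm (H2)}, $\delta$ and $s_+$ depend only on $(d,p)$.
\end{theorem}

\noindent{\it Comments on the results.}

\smallskip
\noindent{\it 1. On the tube.} Condition \eqref{tube} is a hypothesis: we do not claim that every type II solution satisfies it. It involves no derivative, no rate of convergence and no symmetry. The center is fixed, or moves at constant velocity after a Galilean transformation. The solutions of \cite{MRR} are single bubbles. Indeed, their profile differs from $Q$ by $o(Q)$, and their remainder $\varepsilon$ satisfies $\|\varepsilon\|_{L^\infty}\to0$ and $\|\varepsilon\|_{\dot H^s}\lesssim\la^{s-s_c}$ for some $s_c<s<d/2$. The radial Sobolev inequality then gives $|\varepsilon(y)|\lesssim(\la|y|)^{s-s_c}|y|^{-\sigma}$. Hence every speed in Theorem \ref{thmmain}(i) occurs for the pairs $(d,p)$ covered by \cite{MRR}.

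\smallskip
\noindent{\it 2. On the slowest speed.} Let $d\geq26$, so that $2<\alpha<4$. Theorem \ref{thmtube} with $L=2$ shows that every sufficiently regular solution which blows up in a fixed tube satisfies $\la(t)\lesssim(T-t)^{2/\alpha}$. Thus such a blow up is of type II, and the first speed of \cite{MRR} is the slowest one.

\smallskip
\noindent{\it 3. On regularity.} In the tube, a speed such as $(T-t)^\beta|\log(T-t)|^{\beta'}$ with $\alpha\beta\notin\N$ or $\beta'\neq0$ forces the data to have finite Sobolev regularity. This agrees with the limited regularity in \cite{Li}.

\smallskip
\noindent{\it 4. What is left open.} We do not decide whether cases (ii) and (iii) of Theorem \ref{thmmain} occur. A deep minimum of $\la$ followed by a rebound may emit high frequency radiation which stays in our norms. We control this radiation only up to the order allowed by (H2).

\medskip
\noindent{\bf Notations.} We let
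$$a(t)=\la(t)^\alpha,\qquad M(\tau)=\sup_{T-\tau\leq t<T}a(t).$$
Given an integer $k\geq2$, we write $q=k-\frac12$ and
$$\cN_k(t)=\|r^{-1}\pa_t^ku(t)\|_{L^2},\qquad {\rm d}_J(f)=\inf_{\deg P<k}\|f-P\|_{L^\infty(J)},$$
where $J$ is a time interval and $P$ a polynomial. Whenever $k$ is used, we assume $s_+\geq2k+d$. The derivative of $F$ at $Q$ is $Q^{p-1}\cS$, with $\cS z=p\Re z+i\Im z$. Constants $C$ do not depend on $u$ or on $\delta$. Constants $C_u$ may depend on both, but not on the running time or scale. Averages are denoted by $\fint$.

\subsection{Strategy of the proof}\

\smallskip
\noindent\underline{\emph{(i) Smoothing below scaling}}. The linearized flow near $Q_{\la(t)}$ satisfies the Kato estimate for $\|w/r\|_{L^2_{t,x}}$, uniformly over all slowly varying $\la$. The positivity behind this is the comparison with the sharp Hardy potential which gives the Morawetz estimate of \cite{MRR}.

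\smallskip
\noindent\underline{\emph{(ii) Time derivatives}}. We apply this estimate to $\pa_t^ku$, and bound the nonlinear terms by interpolation in time at each fixed $x$. Only the core contributes. An interval of length $h$ on which $\la$ changes by a fixed factor adds $\la^{2\mu}h^{-2q}$ to $\int\cN_k^2$.

\smallskip
\noindent\underline{\emph{(iii) The tail}}. By \eqref{tail}, $u/R\simeq1-\kappa a(t)r^{-\alpha}$ at distance $r=K\la$. In the norm $\cN_k$, this tail outweighs the core by the factor $K^{\mu-\alpha}=K^\nu$. So if $a$ is far from polynomials on an interval, then $\cN_k$ is much larger there than the source in (ii). This allows us to absorb the source, and forces $a$ to be locally polynomial.

\smallskip
\noindent\underline{\emph{(iv) Quantization}}. A positive function which is close to polynomials at all small scales vanishes to an integer order. An elliptic estimate on time slices then improves the errors by a power of $T-t$, and gives \eqref{law}.

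\smallskip
Section \ref{seclin} contains (i), and Section \ref{sectrap} contains (ii) and (iii). The integer $\ell$ is identified in Section \ref{secquant}, and the theorems are proved in Section \ref{secend}.

\section{The linearized flow}\label{seclin}

\begin{proposition}[Smoothing near a modulated ground state]\label{propsmooth}
There exist $b_0,C>0$ with the following property. Let $\la>0$ be continuous on $[t_0,t_1]$ and satisfy
\begin{equation}\label{slow}
|\la(t)^2-\la(t')^2|\leq b_0\big(\la(t)^2+|t-t'|\big)\quad\mbox{for all }t,t'.
\end{equation}
If $w\in\mathcal C([t_0,t_1],H^2)$ solves $i\pa_tw+\Delta w+Q_{\la(t)}^{p-1}\cS w=f_1+f_2$, then
$$\|w\|_{L^\infty L^2}+\|w/r\|_{L^2L^2}\leq C\big(\|w(t_0)\|_{L^2}+\|rf_1\|_{L^2L^2}+\|f_2\|_{L^1L^2}\big).$$
\end{proposition}

Let $V_\la=r^2Q_\la^{p-1}$. Since $\Lambda Q>0$, this is an increasing function of $r/\la$, and
\begin{equation}\label{hardypot}
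0\leq pV_\la\leq n^2-\nu^2 .
\end{equation}

\subsection{The free resolvent}
We recall from \cite{KY} that $\|r^{-1}e^{it\Delta}w_0\|_{L^2L^2}\leq C\|w_0\|_{L^2}$, and that
$$\cK h=\frac ir\int_{-\infty}^te^{i(t-t')\Delta}\frac{h(t')}r\,dt'$$
is bounded on $L^2(\R\times\R^d)$. It acts on the time frequency $e^{-i\omega t}$ by $\cK_\omega=r^{-1}(-\Delta-\omega-i0)^{-1}r^{-1}$.

Fix a real spherical harmonic $Y$ of degree $j$, and let $n_j=n+j$. We identify $f(r)Y$ with $r^{d/2}f\in L^2(dy)$, where $y=\log r$. Then $\cK_\omega$ has the kernel
$$\cK_\omega(y,y')=\frac{i\pi}2J_{n_j}(\sqrt\omega\,r_<)H^{(1)}_{n_j}(\sqrt\omega\,r_>),\qquad \cK_0(y,y')=\frac{e^{-n_j|y-y'|}}{2n_j},$$
with $\Im\sqrt\omega\geq0$, $r_<=\min(r,r')$ and $r_>=\max(r,r')$. This kernel is continuous in $\omega$. The asymptotics of Bessel functions at $0$ and $\infty$ bound it by $C_j(r_</r_>)^{1/2}(1+|\omega|^{1/2}r_<)^{-1}$, and therefore
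\begin{equation}\label{kernel}
|\cK_\omega(y,y')|\leq C_j\,e^{-|y-y'|/4}\big(1+|\omega|^{1/2}r_>\big)^{-1/4}.
\end{equation}
For large $j$ we use a Morawetz multiplier, in the manner of \cite{PV}.

\begin{lemma}[High harmonics]\label{lemhigh}
Let $N^2=n_j^2-\frac14$. On harmonics of degree $j$, $\|\cK_\omega\|\leq15/N$ for all $\omega\in\R$.
\end{lemma}

\begin{proof}
Let $f\in\mathcal C_c^\infty(0,\infty)$, and let $\phi$ be the regular outgoing solution of $-\phi''+(N^2r^{-2}-\omega)\phi=f$. Set $X=\|\phi/r\|$ and $G=\|rf\|$, with norms in $L^2(dr)$. We must show $NX\leq15G$. For $\omega\leq0$, multiplication by $\bar\phi$ gives $N^2X\leq G$.

For $\omega>0$ we scale to $\omega=1$. Then $\phi\sim c\,e^{ir}$ at infinity, and $|c|^2=-\Im\int f\bar\phi\leq GX$. Let $\zeta=Nr/(N+r)$. Multiplication by $2\zeta\bar\phi'+\zeta'\bar\phi$ gives
$$\int2\zeta'|\phi'|^2+\Big(\frac{2N^2\zeta}{r^3}-\frac{\zeta'''}2\Big)|\phi|^2=2N|c|^2+\Re\int f(2\zeta\bar\phi'+\zeta'\bar\phi).$$
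The bracket on the left is at least $N^2\zeta'/r^2$. Moreover $\zeta=r\sqrt{\zeta'}$ and $\zeta'\leq1$. Hence
$$I:=\int\zeta'\big(|\phi'|^2+N^2r^{-2}|\phi|^2\big)\leq3NGX+G^2 .$$
Multiplication by $\zeta'\bar\phi$ alone gives $\int\zeta'|\phi|^2\leq I+GX$, because $\zeta'''\geq0$. As $N^2r^{-2}\leq2\zeta'(1+N^2r^{-2})$, we obtain $N^2X^2\leq14NGX+4G^2$.
\end{proof}

\subsection{The case of a constant scale}

\begin{lemma}\label{lemfrozen}
On harmonics of degree $j$, for every constant $\la>0$ and every $\varsigma\in[0,1]$,
$$\|z\|_{L^2L^2}\leq C_j\|(1-\varsigma\cK V_\la\cS)z\|_{L^2L^2}.$$
\end{lemma}

\begin{proof}
{\bf step 1} Reduction. The map $\cS$ couples the frequencies $\pm\omega$, so we consider the pair $Z=(\hat z(\omega),\overline{\hat z(-\omega)})$ for $\omega>0$. On this pair, $\cS$ acts by a real symmetric matrix $\mathbf S$ with eigenvalues $1$ and $p$. By Plancherel and scaling, it suffices to prove
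$$\|Z\|\leq C_j\|(1-\mathbf KU)Z\|,\qquad\mathbf K={\rm diag}(\cK_1,\cK_{-1}),\qquad U=\varsigma V_\la\mathbf S,$$
in $L^2(dy,\mathbb C^2)$, uniformly in $\la$ and $\varsigma$.

Suppose that $\|Z_i\|=1$ and $(1-\mathbf KU_i)Z_i\to0$. Along a subsequence, $Z_i\rightharpoonup Z$ and $U_i\to U$ pointwise, where $U=\varsigma V_\la\mathbf S$ with $\la\in[0,\infty]$. Thus $Z=\mathbf KUZ$.

Let $\mathbf A=\mathbf 1_{y<0}\cK_0\mathbf 1_{y<0}$. The kernel of $\mathbf K-\mathbf A$ is $O(e^{-|y-y'|/4})$, and it tends to zero as $|y|\to\infty$ with $y-y'$ bounded. Hence $\mathbf K-\mathbf A$ is compact. If $Z=0$, then $(1-\mathbf AU_i)Z_i\to0$. This is impossible, since $\|\mathbf A\|\leq n^{-2}$ and so $\|\mathbf AU_i\|\leq1-\nu^2/n^2$ by \eqref{hardypot}. Therefore $Z\neq0$.

\step2 Decay. Let $UZ=(h_1,h_2)$ and $Z=(z_1,z_2)$. The number $\langle Z,UZ\rangle=\langle\mathbf KUZ,UZ\rangle$ is real, and its imaginary part equals $\frac\pi2|\int J_{n_j}h_1\,dy|^2$. So this integral vanishes, and
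$$z_1(y)=\frac{i\pi}2\int_y^\infty\big(J_{n_j}(r)H^{(1)}_{n_j}(r')-H^{(1)}_{n_j}(r)J_{n_j}(r')\big)h_1(y')\,dy' .$$
For $r,r'\geq1$, this kernel is $O((rr')^{-1/2})$, and that of $\cK_{-1}$ is $O((rr')^{-1/2}e^{-|r-r'|})$. Hence $\Omega(\rho)=\|Z\|_{L^2(r>\rho)}$ satisfies
$$\Omega(\rho)\leq C\rho^{-1}\Omega(\rho/2)+Ce^{-\rho/2}\quad\mbox{for }\rho\geq2 .$$
It follows that $\Omega$ decays faster than any power.

\step3 Virial identity. Let $v$ be the function on $\R^d$ which corresponds to $rZ$. Then $v/r\in L^2$, and
$$-\Delta v-{\rm diag}(1,-1)v=r^{-2}Uv\quad\mbox{for }r>0 .$$
By interior estimates for this ODE, $\nabla v\in L^2$, and $v$ and $\nabla v$ decay rapidly. We multiply by $(x\cdot\nabla+\frac d2)\bar v$ and take the real part. The boundary terms at the origin vanish along a sequence of radii. Since $\pa_rU\geq0$, we get
$$\int|\nabla v|^2=\int r^{-2}\Big(U-\frac r2\pa_rU\Big)v\cdot\bar v\leq(n^2-\nu^2)\int\frac{|v|^2}{r^2}.$$
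Hardy's inequality forces $v=0$, a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{propsmooth}}
We extend $\la$ by constants to $\R$, which preserves \eqref{slow}. Let $V=V_{\la(t)}$ and $\mathcal A_\varsigma=1-\varsigma\cK V\cS$.

\step1 A priori bound. We claim that for $b_0$ small,
\begin{equation}\label{apriori}
\|z\|\leq C\|\mathcal A_\varsigma z\|\quad\mbox{in }L^2(\R\times\R^d),\qquad\varsigma\in[0,1].
\end{equation}
The operator preserves each harmonic, and Lemma \ref{lemhigh} gives \eqref{apriori} for all large $j$. We may thus fix $j$.

Let $\phi\in\mathcal C_c^\infty(-1,1)$ be real with $\int\phi^2=1$, and let $D,A\gg1$. For $b,s\in\R$, set
$$\phi_b(y)=D^{-\frac12}\phi\Big(\frac{y-b}D\Big),\qquad\psi_{b,s}(t)=(Ae^{2b})^{-\frac12}\phi\Big(\frac{t-s}{Ae^{2b}}\Big),\qquad\chi=\psi_{b,s}\phi_b .$$
Then $\iint\chi^2\,db\,ds=1$, and
\begin{equation}\label{ims}
(1-\varsigma\cK V_{\la(s)}\cS)\chi z=\chi\mathcal A_\varsigma z+\varsigma[\chi,\cK]V\cS z+\varsigma\cK\chi(V-V_{\la(s)})\cS z .
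\end{equation}
We split $[\chi,\cK]=\psi_{b,s}[\phi_b,\cK]+[\psi_{b,s},\cK]\phi_b$. Since $\|\phi_b(y)-\phi_b(y')\|_{L^2(db)}\leq C|y-y'|/D$, the bound \eqref{kernel} and Minkowski's inequality give
$$\iint\|\psi_{b,s}[\phi_b,\cK]h\|^2\,db\,ds\leq CD^{-2}\|h\|^2 .$$
By \eqref{kernel} and dominated convergence, the map $\omega\mapsto\cK_\omega\mathbf 1_{|y|\leq D}$ is continuous in Hilbert--Schmidt norm and vanishes at infinity. It thus has a bounded modulus of continuity $\varpi_D$. Plancherel's identity in $s$ and scaling give
$$\iint\|[\psi_{b,s},\cK]\phi_bh\|^2\,db\,ds\leq C\|h\|^2\int|\hat\phi(\omega)|^2\varpi_D(|\omega|/A)^2\,d\omega,$$
which tends to $0$ as $A\to\infty$.

Finally, on the support of $\chi$ we have $|t-s|\leq Ae^{2D}r^2$. The function $V_\la$ is uniformly continuous in the variable $\log(1+\la^2/r^2)$. So \eqref{slow} implies that $|V-V_{\la(s)}|$ is uniformly small on this support when $b_0$ is small.

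We apply Lemma \ref{lemfrozen} to $\chi z$, insert \eqref{ims}, square, and integrate in $(b,s)$. Choosing successively $D$ large, $A$ large and $b_0$ small, we obtain \eqref{apriori}.

\step2 Conclusion. By \eqref{apriori} and the method of continuity, $\mathcal A_1$ is invertible. The same argument applies in the invariant subspace of functions which vanish for $t<t_1$. Hence $\mathcal A_1^{-1}$ preserves this subspace.

Let $z=\mathbf 1_{[t_0,t_1]}w/r$. Duhamel's formula reads $\mathcal A_1z=z_0-\cK(rf_1)$ for $t\leq t_1$. Here $z_0$ is the contribution of $w(t_0)$ and $f_2$, and $\|z_0\|\leq C(\|w(t_0)\|_{L^2}+\|f_2\|_{L^1L^2})$ by the free smoothing estimate. The values of $\mathcal A_1z$ for $t>t_1$ do not affect $z$ on $t\leq t_1$, so the bound on $w/r$ follows. The bound in $L^\infty L^2$ then follows from
$$\frac d{dt}\|w\|_{L^2}^2\leq C\|w/r\|_{L^2}^2+2\|rf_1\|_{L^2}\|w/r\|_{L^2}+2\|f_2\|_{L^2}\|w\|_{L^2}.\qquad\qed$$

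\section{The trapped regime}\label{sectrap}

From now on, $u$ blows up in the $\delta$-tube with $\delta$ small. We take $t_0=T-\tau_0$ so close to $T$ that $\tau_0\leq1$ and the properties of Definition \ref{deftube} hold on $[T-2\tau_0,T)$. The same applies to the bound $\la(t')\leq B\la(t)$ for $t'\geq t$, when (H1) is assumed.

\subsection{Slow variation of the parameters}

\begin{lemma}\label{lemslow}
If $\tau_0$ is small, then on $[T-2\tau_0,T)$ the bound \eqref{slow} holds with $b_0=C\delta$, and $|e^{i\theta(t)}-e^{i\theta(t')}|\leq C\delta$.
\end{lemma}

\begin{proof}
Let $\chi\geq0$ be a nonzero bump function supported in the unit ball, and let $\Phi(z)=\int Q_z\chi$. Then $\Phi$ is bounded on $(0,\infty)$, and $\Phi'<0$. For $\rho\leq r_0$, let $I_\rho(t)=\rho^{\sigma-d}\int u\,\chi(x/\rho)$. Since $e^{i\theta}Q_\la$ is stationary and $Q_\la^p\leq R^p\in L^1_{\rm loc}$, we deduce from \eqref{nls} and \eqref{tube} that
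$$I_\rho=e^{i\theta}\Phi(\la/\rho)(1+O(\delta)),\qquad|I_\rho'|\leq C\delta\rho^{-2}.$$
The choice $\rho=r_0$ gives the claim on $\theta$. The choice $\rho=\la(t)$ gives $|\la(t')/\la(t)-1|\leq C\delta$ for $|t'-t|\leq\la(t)^2$. We go from $t$ to $t'$ in steps of length $\la^2$, and sum the increments of $\la^2$ to obtain \eqref{slow}.
\end{proof}

After a constant rotation and a change of $\delta$ into $C\delta$, we may assume that $\theta=0$. Letting $t'\to T$ in \eqref{slow} gives $\la(t)^2\leq T-t$, so
\begin{equation}\label{typeII}
M(\tau)\leq\tau^{\alpha/2}.
\end{equation}

\subsection{The tail measures the scale}
Let
$$\cT_\rho(t)=\fint_{\rho<r<2\rho}\frac{r^\alpha}\kappa\Big(1-\frac{\Re u(t,x)}{R(x)}\Big)dx .$$
If $K\geq1$, $\la(t)\leq\hat\la$ and $\rho=K\hat\la\leq r_0/2$, then \eqref{tail} and \eqref{tube} give
\begin{equation}\label{readtail}
|\cT_\rho(t)-a(t)|\leq C\hat\la^\alpha\big(K^{-g}+\delta K^\alpha\big).
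\end{equation}

\begin{lemma}\label{lemtail}
Let $k\geq2$ and $\e>0$, and let $\delta$ be small in terms of $(k,\e)$. For every sufficiently small $\hat\la$, and every compact interval $J\subset[T-2\tau_0,T)$ on which $\la\leq\hat\la$,
\begin{equation}\label{polyapprox}
{\rm d}_J(a)\leq\e\,\hat\la^\alpha\Big(1+\hat\la^{-\mu}|J|^k\fint_J\cN_k\Big).
\end{equation}
\end{lemma}

\begin{proof}
By Cauchy--Schwarz, $|\cT_\rho^{(k)}|\leq C\rho^{\alpha+\sigma+1-d/2}\cN_k=C\rho^{-\nu}\cN_k$. With $\rho=K\hat\la$, Taylor's formula gives
$${\rm d}_J(\cT_\rho)\leq CK^{-\nu}\hat\la^{\alpha-\mu}|J|^k\fint_J\cN_k .$$
We add \eqref{readtail}, and choose first $K$ large and then $\delta$ small.
\end{proof}

\subsection{Control of the time derivatives}
Let $E_k(\tau)=\int_{t_0}^{T-\tau}\cN_k^2\,dt$.

\begin{proposition}\label{propE}
Let $k\geq2$, and assume that either {\rm (H1)} holds or $k<2m$. If $\delta$ is small in terms of $(k,B)$ and $\tau_0$ is small enough, then
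\begin{equation}\label{mainE}
E_k(\tau)\leq C_u+C\int_\tau^{2\tau_0}M(\tau')^{2m}\,\tau'^{-2k}\,d\tau',\qquad0<\tau\leq\frac{\tau_0}4 .
\end{equation}
\end{proposition}

\begin{proof}
The constants are chosen in the order $\eta$, $A$, $\e$, $\delta$, $\tau_0$. Fix $T_1\in(T-\tau_0/2,T)$. All bounds below are uniform in $T_1$.

We cut $[t_0,T_1)$ into windows $I_i=[t_{i-1},t_i]$. Let $\la_i=\la(t_{i-1})$ and $H_i=\frac12(T_1-t_{i-1})$. The length $h_i=|I_i|$ is the largest number $h_i\leq H_i/A$ such that $|\log(\la/\la_i)|\leq\eta$ on $I_i$. Then $t_i\uparrow T_1$, and $h_1$ is bounded below uniformly in $T_1$.

\step1 The source comes from the core. We claim that for $\eta=\eta(k)$ small and every $N\geq 1$,
\begin{equation}\label{windows}
\int_{t_0}^{t_N}\cN_k^2\leq C_u+C\sum_{i\leq N}\la_i^{2\mu}h_i^{-2q}.
\end{equation}
The function $w=\pa_t^ku$ solves $i\pa_tw+\Delta w+F'(u)w=\mathcal R$. The term $\mathcal R$ is a linear combination of the expressions
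$$F^{(j)}(u)[\pa_t^{k_1}u,\dots,\pa_t^{k_j}u],\qquad2\leq j\leq p,\quad k_l\geq1,\quad\sum k_l=k .$$
On any interval $J$, the Gagliardo--Nirenberg inequality \cite{Nir} in $L^{2k/k_l}(J)$ and H\"older's inequality give
\begin{equation}\label{moser}
\Big\|\prod_{l=1}^jv^{(k_l)}\Big\|_{L^2(J)}\leq C\|v\|_{L^\infty(J)}^{j-1}\big(\|v^{(k)}\|_{L^2(J)}+|J|^{-q}\|v\|_{L^\infty(J)}\big).
\end{equation}
We apply it in the time variable, for fixed $x$.

Let $r\leq r_0$. Choose $K_0$ so that $Q\geq(1-\eta)R$ outside the ball of radius $K_0/2$. Call $I_i$ inner if $r\leq K_0\la_i$, and outer otherwise. We merge each maximal run of consecutive outer windows with $i\leq N$ into a single interval, and keep the inner windows as they are. On each of the resulting pieces $J$,
$$u(t,x)=c_J(1+O(\eta)),\qquad0<c_J\leq R(x),$$
provided $\delta\leq\eta$. Here $c_J=Q_{\la_i}(x)$ on an inner window, since $0<\Lambda Q\leq\sigma Q$, and $c_J=R(x)$ on a merged run.

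A merged run is either the whole of $[t_0,t_N]$, or it contains a window adjacent to an inner one. Such a window satisfies $r\leq2K_0\la_i$. Hence
$$\sum_J|J|^{-2q}\leq h_1^{-2q}+\sum_{i\leq N}h_i^{-2q}\,\mathbf 1_{r\leq2K_0\la_i}.$$
We apply \eqref{moser} to $v=u-c_J$ and use $R^{p-1}=Cr^{-2}$. This gives
$$\int_{t_0}^{t_N}r^2|\mathcal R|^2dt\leq\frac{C\eta^2}{r^2}\Big(\int_{t_0}^{t_N}|w|^2dt+R^2\sum_J|J|^{-2q}\Big).$$
Next, $\int_{r<\rho}R^2r^{-2}dx=C\rho^{2\mu}$ and $|F'(u)-Q_\la^{p-1}\cS|\leq C\delta r^{-2}$. So the function $f=\mathcal R-(F'(u)-Q_\la^{p-1}\cS)w$ satisfies, on $[t_0,t_N]$,
$$\|rf\mathbf 1_{r\leq r_0}\|^2_{L^2L^2}\leq C\eta^2\|w/r\|^2_{L^2L^2}+C_u+C_\eta\sum_{i\leq N}\la_i^{2\mu}h_i^{-2q}.$$

For $r>r_0$, the functions $u$ and $Q_\la$ are bounded. We use \eqref{moser} with $v=u$ and $J=[t_0,t_N]$, together with
$$|J|^{-q}\|u\|_{L^\infty(J)}\leq C\big(|J|^{-k}\|u\|_{L^2(J)}+\|w\|_{L^2(J)}\big)$$
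and the conservation of mass. We find
$$\|f\mathbf 1_{r>r_0}\|_{L^1L^2}\leq C'\tau_0\|w\|_{L^\infty L^2}+C_u,$$
where $C'$ does not depend on $\tau_0$. For $\eta$ and $\tau_0$ small, Proposition \ref{propsmooth} and Lemma \ref{lemslow} yield \eqref{windows}.

\step2 Short windows. Let $\mathcal M_i$ be the uncentered Hardy--Littlewood maximal function of $\cN_k\mathbf 1_{[T-2\tau_0,\,T_1-H_i]}$. Let $\bar\la(t)=\sup_{[t,T)}\la$. We claim that
\begin{equation}\label{glaeser}
\la_i^\mu h_i^{-k}\leq C\e\,\mathcal M_i(t)+C\,\bar\la(T_1-3H_i)^\mu H_i^{-k}\quad\mbox{for }t\in I_i,
\end{equation}
where $C$ depends on $A$ but not on $\e$. This is clear if $h_i=H_i/A$. Otherwise,
\begin{equation}\label{exit}
|\log a(t_i)-\log a(t_{i-1})|=\alpha\eta .
\end{equation}
We look for an interval $J\supset I_i$ and numbers $H,a_*$ such that
\begin{equation}\label{nonpoly}
|J|\sim AH,\qquad a_*^mH^{-k}\geq\la_i^\mu h_i^{-k},\qquad\sup_Ja\leq Ca_*,\qquad{\rm d}_J(a)\geq a_*/A .
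\end{equation}

{\it Case {\rm (H1)}.} We take $H=h_i$, $a_*=a(t_{i-1})$ and $J=[t_{i-1},t_{i-1}+AH]$. The function $f(s)=a(t_{i-1}+sH)/a_*$ lies in $[0,B^\alpha]$ on $[0,A]$. Suppose that the last bound in \eqref{nonpoly} fails for a sequence $A\to\infty$. Then the corresponding functions $f$ converge, locally uniformly along a subsequence, to a polynomial which is bounded on $[0,\infty)$. This polynomial is constant, in contradiction with \eqref{exit}.

{\it Case $k<2m$.} Here positivity replaces monotonicity, as in Glaeser's inequality \cite{Gla}. Let $\tilde a(H)$ be the maximum of $a$ on $|t-t_{i-1}|\leq H$. Choose $H\in[h_i,H_i]$ which maximizes $\tilde a(H)^mH^{-k}$, and let $a_*=\tilde a(H)$. If $H\geq H_i/A$, then \eqref{glaeser} holds by its last term. Otherwise, let $J=[t_{i-1}-AH,t_{i-1}+AH]$. With $f$ as above,
$$0\leq f(s)\leq\max(1,|s|)^{k/m}\ \mbox{ on }[-A,A],\qquad\max_{[-1,1]}f=1 .$$
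If the last bound in \eqref{nonpoly} fails for a sequence $A\to\infty$, we obtain in the limit a nonnegative polynomial of subquadratic growth on $\R$. It must equal $1$, which again contradicts \eqref{exit}.

Thus \eqref{nonpoly} holds for a fixed large $A$. We apply \eqref{polyapprox} on $J$ with $\hat\la^\alpha=Ca_*$ and $\e$ small. This gives $a_*^mH^{-k}\leq C\e\fint_J\cN_k$, and \eqref{glaeser} follows.

\step3 Absorption. Let $\tau\leq\frac12(T_1-t_0)$, and set
$$\tilde E(\tau)=\int_{t_0}^{T_1-\tau}\cN_k^2,\qquad G(\tau)=\int_\tau^{T_1-t_0}\bar\la(T_1-2\tau')^{2\mu}\,\tau'^{-2k}\,d\tau' .$$
Since $\bar\la$ is nonincreasing, $G(\tau/2)\leq CG(\tau)$. Choose $N$ so that $t_{N-1}\leq T_1-\tau<t_N$. Then $H_i\geq\tau/2$ for $i\leq N$. We square \eqref{glaeser}, integrate over $I_i$ and sum. By \eqref{windows} and the maximal theorem,
$$\tilde E(\tau)\leq C_u+CG(\tau)+C\e^2\tilde E(\tau/2).$$
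The function $\tilde E$ is bounded, because $T_1<T$. For $\e$ small, iteration gives $\tilde E(\tau)\leq C_u+CG(\tau)$. Letting $T_1\uparrow T$ proves \eqref{mainE}.
\end{proof}

\section{Quantization of the exponent}\label{secquant}

Let $\beta>0$ be a noninteger. We call $\tau$ a \emph{record} if
$$M(\tau')\leq(\tau'/\tau)^\beta M(\tau)\quad\mbox{for all }\tau\leq\tau'\leq2\tau_0 .$$
If $M(\tau)\tau^{-\beta}$ is unbounded, then there are arbitrarily small records, and $M(\tau)\tau^{-\beta}\to\infty$ along them. Given $k$, we say that $\tau$ is \emph{$\Theta$-regular} if
$${\rm d}_J(a)\leq M(\tau)/\Theta\quad\mbox{for }J=[T-\Theta\tau,T-\tau/\Theta].$$

\subsection{Functions which are polynomial at their records}
The next lemma is a growth argument of three annulus type, compare \cite{Sim}.

\begin{lemma}\label{leminteger}
Fix $k$, $\beta$, and $\e_0>0$ with $2\e_0<\min\{\dist(\beta,\mathbb Z),\dist(\alpha/2,\mathbb Z)\}$. There is $\Theta=\Theta(k,\beta,\e_0)$ with the following property. Suppose that $M(\tau)\tau^{-\beta}$ is unbounded, and that all sufficiently small records are $\Theta$-regular. Then there is an integer $\ell\in(\alpha/2,\beta)$ such that for small $\tau$,
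\begin{equation}\label{rough}
C_u^{-1}\tau^{\ell+\e_0}\leq M(\tau)\leq C_u\tau^{\ell-\e_0},\qquad M(\tau)\leq2a(T-\tau).
\end{equation}
\end{lemma}

\begin{proof}
Let $f_\tau(s)=a(T-s\tau)/M(\tau)$, so that $\sup_{(0,1]}f_\tau=1$. For $\Theta_1$ to be chosen, call $\tau$ a \emph{$\beta'$-peak} if $M(s\tau)\leq s^{\beta'}M(\tau)$ for $1\leq s\leq\Theta_1$.

\step1 One step. We claim that there are $s_0\in(0,1)$ and $\Theta_1$ such that, for all integers $0\leq j<\beta$, every $\Theta_1$-regular $(j+1-\e_0)$-peak satisfies
\begin{equation}\label{onestep}
M(s_0\tau)\geq s_0^{j+\e_0}M(\tau).
\end{equation}
Polynomials of degree at most $j$ obey $\sup_{[0,1]}|P|\leq C_js_0^{-j}\sup_{[0,s_0]}|P|$. Fix $s_0$ so that $C_js_0^{\e_0}<1$ for all $j<\beta$. Suppose that \eqref{onestep} fails for a sequence $\Theta_1\to\infty$. Along a subsequence, the functions $f_\tau$ converge to a polynomial $P$, locally uniformly on $(0,\infty)$. The peak condition gives $\deg P\leq j$. The failure of \eqref{onestep} gives $\sup_{[0,s_0]}|P|\leq s_0^{j+\e_0}$ and $\sup_{[s_0,1]}P=1$. This contradicts the choice of $s_0$.

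\step2 Chains. Let $j+\e_0<\beta'\leq j+1-\e_0$, and let $\tau$ be a $\Theta_1$-regular $\beta'$-peak. Let $\tau'$ maximize $M(\tau')\tau'^{-\beta'}$ on $[s_0\tau,\tau]$. Then $\tau'$ is a $\beta'$-peak. It is a record if $\beta'=\beta$ and $\tau$ is a record. By \eqref{onestep}, the value of $M(\tau)\tau^{-\beta'}$ has increased by at least the factor $s_0^{j+\e_0-\beta'}>1$, and so
\begin{equation}\label{chain}
M(\tau')\geq(\tau'/\tau)^{j+\e_0}M(\tau).
\end{equation}
As long as the successive peaks are $\Theta_1$-regular, this produces a chain which tends to $0$, with consecutive ratios at least $s_0$.

We first apply this to records, with $\beta'=\beta$ and $\Theta\geq\Theta_1$. Every small $\tau$ then lies between two consecutive records of a chain. Hence every small $\tau$ is $s_0^{\beta+1}\Theta$-regular. We take $\Theta$ so large that $s_0^{\beta+1}\Theta\geq\Theta_1$.

\step3 The integer. Let $\ell$ be the least integer $j\geq0$ for which there are arbitrarily small $(j+1-\e_0)$-peaks. Then $\ell<\beta$. By \eqref{chain} and the monotonicity of $M$, for all small $\tau'\leq\tau$,
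\begin{equation}\label{lower}
M(\tau')\geq s_0^{2\ell+2}(\tau'/\tau)^{\ell+\e_0}M(\tau).
\end{equation}
With \eqref{typeII}, this gives $\ell+\e_0\geq\alpha/2$, and hence $\ell>\alpha/2$.

By the minimality of $\ell$, no small $\tau$ is an $(\ell-\e_0)$-peak. So the maximum of $M(s)s^{-(\ell-\e_0)}$ on $[\tau',\tau]$ is attained in $[\tau/\Theta_1,\tau]$, and
\begin{equation}\label{upper}
M(\tau')\leq\Theta_1^\ell(\tau'/\tau)^{\ell-\e_0}M(\tau).
\end{equation}
The constants in \eqref{lower} and \eqref{upper} do not depend on $\Theta$. As $\Theta\to\infty$, any limit of functions $f_\tau$ with $\tau$ small is thus a polynomial which is $O(s^{\ell-\e_0})$ at $0$ and $O(s^{\ell+\e_0})$ at infinity, with supremum $1$ on $[0,1]$. It equals $s^\ell$. Hence $f_\tau(1)\geq\frac12$ for $\Theta$ large, and \eqref{rough} follows.
\end{proof}

\subsection{Regularity of the records}

\begin{lemma}\label{lemrecord}
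Assume the hypotheses of Proposition \ref{propE}. Suppose that $m\beta<q$ and that $M(\tau)\tau^{-\beta}$ is unbounded. Given $\Theta$, if $\delta$ is small enough, then all small records are $\Theta$-regular.
\end{lemma}

\begin{proof}
Along records, $M(\tau)^{2m}\tau^{-2q}\to\infty$. So for a small record, \eqref{mainE} and $m\beta<q$ give
$$E_k(\tau/\Theta)\leq C_\Theta M(\tau)^{2m}\tau^{-2q}.$$
On $J=[T-\Theta\tau,T-\tau/\Theta]$ we then have $|J|^k\fint_J\cN_k\leq C_\Theta M(\tau)^m$. We apply \eqref{polyapprox} with $\hat\la^\alpha=\Theta^\beta M(\tau)$, and find ${\rm d}_J(a)\leq C_\Theta\e M(\tau)$. It remains to take $\e$ small.
\end{proof}

Under (H1) we may take $k$ as large as we wish. Under (H2) we are restricted to $k<2m$, so Lemma \ref{lemrecord} only reaches $\beta<2$. To go further, we use $\cN_k$ near the parabolic scale and carry the information inward by an elliptic comparison.

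\begin{lemma}\label{lemrecordtwo}
Assume {\rm (H2)}. Let $\beta=L+\frac12$, and let $k$ be the integer in $[2m-2,2m-1)$. Suppose that $M(\tau)\tau^{-\beta}$ is unbounded. Given $\Theta$, if $\delta$ is small enough, then all small records are $\Theta$-regular.
\end{lemma}

\begin{proof}
{\bf step 1} A global bound. By \eqref{product}, $2m>\mu-\frac12(\alpha+\sigma)$. Hence
$$2m-\frac\nu2>\frac{\mu-\sigma}2\geq\frac d4-\frac32\geq L+3,\qquad\mbox{so that}\qquad\beta<q-\frac\nu2 .$$
Also $\nu\geq2$, since $\mu\geq9$. Choose $\beta_1$ with $\max(1,q/m)<\beta_1<(q+1)/m<2$. There is no integer in $(\alpha/2,\beta_1)$. So Lemmas \ref{leminteger} and \ref{lemrecord}, applied with $k+1<2m$ and $\beta_1$, show that $M(\tau)\leq C_u\tau^{\beta_1}$. The integral in \eqref{mainE} for the index $k$ therefore converges. In other words,
\begin{equation}\label{defW}
W(x)=\|\pa_t^ku(\cdot,x)\|_{L^2(t_0,T)}\quad\mbox{satisfies}\quad\int\frac{W^2}{r^2}<\infty .
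\end{equation}
Fix $\alpha'\in(\alpha,\mu)$ so close to $\alpha$ that $s=\beta\alpha'/\alpha$ is a noninteger and $s<q-\frac\nu2$. In particular, $s<q-1$.

\step2 Setting. Let $\tau_*$ be a small record and $\Gamma=M(\tau_*)\tau_*^{-\beta}$. For $\tau\in[\tau_*,\tau_0]$, let $J_\tau=(T-\tau,T)$ and $\la_\tau=M(\tau)^{1/\alpha}$. Then
\begin{equation}\label{lambdatau}
\la_\tau^{\alpha'}\leq\Gamma^{\alpha'/\alpha}\tau^s .
\end{equation}
Consider the functions
$$D(x)=\tau^{-s}\int u(t,x)\varpi(t)\,dt,\qquad\tau_*\leq\tau\leq\tau_0,$$
where $\varpi\in\mathcal C_c(J_\tau)$ is real, has $L^1$ norm at most $1$, and annihilates the polynomials of degree less than $k$. Let $X(x)$ be the supremum of all these $|D(x)|$; a countable subfamily gives the same supremum. By duality, there are polynomials $\Pi_\tau(\cdot,x)$ of degree less than $k$ with
$$\|u-\Pi_\tau\|_{L^\infty(J_\tau)}=\,{\rm d}_{J_\tau}(u)\leq2\tau^sX .$$
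Taylor's formula also gives ${\rm d}_{J_\tau}(u)\leq C\tau^qW$, so $X\leq CW$.

Let $\eta>0$ be small. For $K$ large and $\delta$ small, we have $|u-R|\leq\eta R$ on $J_\tau$ whenever $K\la_\tau<r<r_0$. We claim that in this annulus
\begin{equation}\label{subsol}
|\Delta D+R^{p-1}\cS D|\leq S:=C\eta^c\frac X{r^2}+C_u\Big(\frac R{r^2}+r^{2(q-1-s)}W\Big),
\end{equation}
where $c=\min(1,k/s-1)>0$.

\step3 Proof of \eqref{subsol}. The left side equals $\tau^{-s}|\int(i\pa_tu+N(u))\varpi\,dt|$, where
$$N(u)=F(u)-F(R)-F'(R)(u-R).$$
For the first term we may replace $u$ by $e=u-\Pi_\tau$. For $0<h\leq\tau$,
$$\|\pa_te\|_{L^\infty(J_\tau)}\leq C\big(h^{-1}\|e\|_{L^\infty(J_\tau)}+h^{q-1}W\big).$$
If $r^2/\eta\leq\tau$, we take $h=r^2/\eta$. Otherwise we take $h=\tau$ and use $\|e\|_{L^\infty}\leq C\tau^qW$. Since $s<q-1$, in both cases $\tau^{-s}\|\pa_te\|_{L^\infty}\leq C\eta r^{-2}X+C_\eta r^{2(q-1-s)}W$.

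For the second term, $|N(u)-N(\Pi_\tau)|\leq C\eta r^{-2}\tau^sX$. Write
$$\Pi_\tau=R\sum_{j<k}c_j(\tau)\Big(\frac{T-t}\tau\Big)^j,\qquad Z=\frac XR+\tau_0^{-s},\qquad\varepsilon=\tau^sZ .$$
Then $|c_0-1|\leq C\eta$, and $|c_j|\leq C\eta$ for $j\geq1$. The coefficients of $N(\Pi_\tau)/R^p$ of degree at least $k$ are bounded by sums of products $\prod|c_{j_l}|$, with at least two factors, $j_l\geq1$ and $\sum j_l\geq k$. We show that each such product is at most $C\eta^c\varepsilon$. This is clear if $\varepsilon\geq\eta$.

Let $\varepsilon<\eta$, and set $\tau_1=Z^{-1/s}\in(\tau,\tau_0]$. Since $|u|\leq2R$, we have $|c_j(\tau_1)|\leq C$. From one dyadic scale $\tau'\in[\tau,\tau_1]$ to the next, $c_j(\tau')\tau'^{-j}$ changes by at most $CZ\tau'^{s-j}$. As $s$ is not an integer, summation gives $|c_j(\tau)|\leq C(\varepsilon^{j/s}+\varepsilon)$. If some $j_l$ exceeds $s$, the product is at most $C\eta\varepsilon$. If not, it is at most $C\varepsilon^{k/s}\leq C\eta^c\varepsilon$. This proves \eqref{subsol}.

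\step4 Comparison. Let $\mathcal H=-\Delta-pR^{p-1}$ and $\psi=r^{-\sigma-\alpha'}$. Then
$$\mathcal H\psi=\kappa'r^{-2}\psi,\qquad\kappa'=(\alpha'-\alpha)(\alpha+2\nu-\alpha')>0 .$$
We fix $\eta$ so that $C\eta^c\leq\kappa'/2$ in \eqref{subsol}. This also fixes $K$.

For $r\leq r_0$ we have $|D|\leq2\tau^{-s}R$. By \eqref{lambdatau}, this implies
$$|D|\leq C_1\psi\quad\mbox{for }r\leq\min(2K\la_\tau,r_0),\qquad C_1=2c_\infty(2K)^{\alpha'}\Gamma^{\alpha'/\alpha}.$$
Together with \eqref{subsol} and Kato's inequality, this shows that $v=\max(|D|,C_1\psi)$ satisfies
$$\mathcal Hv\leq S+\kappa'C_1r^{-2}\psi$$
in distributions on the whole punctured ball $0<r<r_0$. The right side does not depend on $D$. Taking finite maxima and a monotone limit, we see that $\max(X,C_1\psi)$ satisfies the same inequality.

Write the spherical mean of $\max(X,C_1\psi)$ as $\psi\,Y(y)$, with $y=\log r$. Then
$$-Y''-2(\mu-\alpha')Y'+\frac{\kappa'}2Y\leq\kappa'C_1+\mathsf g(y),\qquad\sup_{y\leq\log r_0}\int_{y-1}^y\mathsf g\leq C_u,$$
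with $\mathsf g\geq0$. For the bound on $\mathsf g$, we used that the average of $W$ on a dyadic shell is at most $C_ur^{-\sigma-\mu}$ by \eqref{defW}, and that $2(q-s)>\mu-\alpha'$.

Since $X\leq2\tau_*^{-s}R$, we have $Y=C_1$ near $-\infty$. Since $X\leq CW$, we have $Y\leq C_1+C_u$ at some point of $(\log r_0-1,\log r_0)$. The Green function of the above operator decays exponentially in both directions, so the maximum principle gives $Y\leq2C_1+C_u$ for $y\leq\log r_0-1$. The constant $C_u$ does not depend on $\tau_*$, while $\Gamma\to\infty$ as $\tau_*\to0$. Hence $Y\leq3C_1$ there for small records.

\step5 Conclusion. Let $\tau=\Theta\tau_*$, $\hat\la^\alpha=\Gamma\tau^\beta=\Theta^\beta M(\tau_*)$ and $\rho=K'\hat\la$. Then $\la\leq\hat\la$ on $J_\tau$, and
$${\rm d}_{J_\tau}(\cT_\rho)\leq C\rho^{\alpha-\alpha'}\tau^sC_1=CK^{\alpha'}K'^{\,\alpha-\alpha'}\hat\la^\alpha .$$
We add \eqref{readtail}, and choose $K'$ large and then $\delta$ small. This gives ${\rm d}_{J_\tau}(a)\leq M(\tau_*)/\Theta$.
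\end{proof}

\section{The sharp law and proof of the theorems}\label{secend}

\subsection{Proof of Theorem \ref{thmtube}}
We fix $0<\e_0\ll\e_1\ll\e_2\ll1$, depending only on $(d,p)$. The constants in exponents $O(\e_i)$ below depend only on $(d,p)$. The constants in $\lesssim$ may depend on $u$.

\step1 The rough law. Let $\beta=L+\frac12$. If $M(\tau)\tau^{-\beta}$ is bounded, we are in the first alternative. Assume it is not. Under (H1) we use Lemma \ref{lemrecord} with $k$ large, and under (H2) we use Lemma \ref{lemrecordtwo}. In both cases, Lemma \ref{leminteger} gives \eqref{rough} for an integer $\ell$ with $\alpha/2<\ell\leq L$. In particular, $\mathcal B(u)<2$.

We may therefore apply Proposition \ref{propE} again, with $B=2$ and a new index $k$ such that $q>\max(mL,d/2)$. For small $\tau$, let
$$J=[T-\tau,T-\tau/4],\qquad\la_*=\tau^{\ell/\alpha},\qquad\rho_i=\la_*\tau^{-\e_i}\quad(i=1,2).$$
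Then \eqref{rough} and \eqref{mainE} give
\begin{equation}\label{roughbis}
\la(t)=\la_*\tau^{O(\e_0)}\ \mbox{ on }J,\qquad\|\cN_k\|_{L^2(J)}\lesssim\la_*^\mu\,\tau^{-q-m\e_0}.
\end{equation}

\step2 The core is almost stationary. For each $x$, interpolation in time gives
$$\|\pa_tu\|_{L^\infty(J)}\lesssim\|u\|_{L^\infty(J)}^{1-1/q}\|\pa_t^ku\|_{L^2(J)}^{1/q}+\tau^{-1}\|u\|_{L^\infty(J)}.$$
We integrate in $x$ and use \eqref{roughbis} and $\mu+1=\frac d2-\sigma$. For $t\in J$, this yields
\begin{equation}\label{ut}
\|\pa_tu(t)\|_{L^{2q}(r<\rho_2)}\lesssim\la_*^{-\sigma+\frac d{2q}}\,\tau^{-1-O(\e_2)}.
\end{equation}
Let $\xi(t)$ be a maximum point of $|u(t)|$, let $\vartheta(t)=\arg u(t,\xi(t))$, and set
$$U(y)=\la^\sigma e^{-i\vartheta}u(t,\xi+\la y),\qquad|y|\leq K:=\rho_2/(2\la).$$
Then $U(0)=1$ and $\nabla\Re U(0)=0$. By \eqref{tube}, $|\xi|\leq C\sqrt\delta\,\la$ and $|U-Q|\leq C\sqrt\delta\,Q$. By \eqref{nls} and \eqref{ut},
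$$\|\Delta U+F(U)\|_{L^{2q}(|y|\leq K)}\lesssim\tau^{\frac{2\ell}\alpha-1-O(\e_2)}.$$
The exponent $2\ell/\alpha-1$ is positive, and is bounded below in terms of $(d,p)$. Since $K=\tau^{-\e_2+O(\e_0)}$, Lemma \ref{lemelliptic} gives $|U-Q|\lesssim(\langle y\rangle/K)^{\beta_0}Q$. Hence, for $t\in J$ and $r\leq2\rho_1$,
\begin{equation}\label{corebis}
u(t,x)=e^{i\vartheta}Q_\la(x-\xi)\big(1+O(\tau^{\beta_0(\e_2-\e_1)})\big).
\end{equation}
This proves \eqref{core}.

\step3 Polynomial approximation with a power gain. Since $\alpha\notin2\N$, there is a continuous radial function $\chi$, supported in $1\leq r\leq2$, such that
$$\int\chi\,r^{-2\sigma-2j}dx=0\ \mbox{ for all integers }0\leq j\leq\tfrac{\alpha+1}2,\qquad-2\kappa c_\infty^2\int\chi\,r^{-2\sigma-\alpha}dx=1 .$$
Let
$$\cT(t)=\rho_1^{2\sigma+\alpha-d}\int\chi(x/\rho_1)\,|u(t,x)|^2\,dx .$$
This quantity is insensitive to the phase. It is also insensitive to $\xi$ at the order we need, because the spherical mean of $|x-\xi|^{-2\sigma}$ is $r^{-2\sigma}$ times a power series in $|\xi|^2/r^2$. By \eqref{tail} and \eqref{corebis}, on $J$ we have
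$$|\cT-a|\lesssim\rho_1^\alpha\Big[(\la/\rho_1)^{\alpha+g}+\tau^{\beta_0(\e_2-\e_1)}\Big]\lesssim\tau^{\ell+g\e_1-O(\e_0)} .$$

Let $\Pi(t,x)$ be the Taylor polynomial of $u$ in time, of degree $k-1$, at $T-\tau$. By \eqref{roughbis},
$$\Big(\fint_{\rho_1<r<2\rho_1}\|u-\Pi\|_{L^\infty(J)}^2\,dx\Big)^{1/2}\lesssim\tau^q\rho_1^{1-d/2}\|\cN_k\|_{L^2(J)}\lesssim\rho_1^{-\sigma}\tau^{\mu\e_1-m\e_0}.$$
Replacing $u$ by $\Pi$ in $\cT$ produces a polynomial $P_\tau$ in $T-t$, of degree at most $2k-2$. The error is $O(\rho_1^\alpha\tau^{\mu\e_1-m\e_0})=O(\tau^{\ell+\nu\e_1-m\e_0})$. As $\e_0\ll\e_1$, we conclude that
\begin{equation}\label{campanato}
|a-P_\tau|\lesssim\tau^{\ell+2\e_0}\quad\mbox{on }[T-\tau,T-\tau/4].
\end{equation}

\step4 Summation. We argue as in Campanato's theorem \cite{Cam}. Let $p_j(\tau)$ be the coefficient of $(T-t)^j$ in $P_\tau$. Comparing $P_\tau$ and $P_{\tau/2}$ on their common interval gives
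$$|p_j(\tau)-p_j(\tau/2)|\lesssim\tau^{\ell+2\e_0-j}.$$
Along dyadic $\tau\to0$, we deduce that $p_j(\tau)=p_j+O(\tau^{\ell+2\e_0-j})$ for some constants $p_j$ if $j\leq\ell$, and $p_j(\tau)=O(\tau^{\ell+2\e_0-j})$ if $j>\ell$. Hence
$$a(t)=\sum_{j\leq\ell}p_j(T-t)^j+O\big((T-t)^{\ell+2\e_0}\big).$$
The upper bound in \eqref{rough} forces $p_j=0$ for $j<\ell$, and the lower bound forces $p_\ell>0$. This is \eqref{law}.

We have used finitely many indices $k$, which determines $s_+$, and finitely many smallness conditions on $\delta$. Under (H2) none of them involves $B$, and $L\leq d/4$. This completes the proof. \qed

\subsection{Proof of Theorem \ref{thmmain}}
Suppose that $\mathcal B(u)<\infty$. Then Theorem \ref{thmtube} applies under (H1) for every $L$. Either \eqref{law} holds for some $L$, which is case (i), or $\la^\alpha=O((T-t)^{L+1/2})$ for all $L$, which is case (ii). If $\mathcal B(u)=\infty$, then \eqref{law} is impossible, and Theorem \ref{thmtube} under (H2) gives the bound in case (iii). \qed

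\appendix

\section{Elliptic stability of the ground state}

Consider the numbers
$$\nu_j=\sqrt{\nu^2+j(j+d-2)},\qquad\mu_j=\sqrt{\mu^2+j(j+d-2)},\qquad j\geq0 .$$
Fix $\beta_0>0$ so small that none of them lies in $(\mu,\mu+\beta_0]$. The proof of the following lemma is the usual rescaling argument for weighted elliptic estimates.

\begin{lemma}\label{lemelliptic}
Let $\varrho>d$. There are $\delta_0,C>0$ with the following property. Let $K\geq1$, and let $U$ be $\mathcal C^2$ on $\{|y|\leq K\}$, with
$$|U-Q|\leq\delta_0Q,\qquad U(0)=1,\qquad\nabla\Re U(0)=0 .$$
Then, with $f=\Delta U+F(U)$,
$$|U-Q|\leq C\langle y\rangle^{\beta_0-\sigma}\big(K^{-\beta_0}+K^{2+\sigma}\|f\|_{L^\varrho}\big).$$
\end{lemma}

\begin{proof}
Otherwise there is a sequence of counterexamples $U_i$ with $\delta_0\to0$, such that
$$S_i=\max\langle y\rangle^{\sigma-\beta_0}|U_i-Q|\geq i\big(K_i^{-\beta_0}+K_i^{2+\sigma}\|f_i\|_{L^\varrho}\big).$$
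Let the maximum be attained at $y_i$, and let $\rho_i=\langle y_i\rangle$. Since $S_i\leq C\rho_i^{-\beta_0}$, we have $K_i/\rho_i\to\infty$. Set $D_i=(U_i-Q)/S_i$. It solves
$$\Delta D_i+Q^{p-1}(\cS+o(1))D_i=f_i/S_i .$$
Interior $W^{2,\varrho}$ estimates give compactness in $\mathcal C^1_{\rm loc}$ in each of the two cases below.

{\it Case $\rho_i\to\infty$.} The functions $\rho_i^{\sigma-\beta_0}D_i(\rho_i\,\cdot)$ converge along a subsequence to a nonzero solution of $\Delta D+R^{p-1}\cS D=0$ on $\R^d\setminus\{0\}$, with $|D|\leq r^{\beta_0-\sigma}$. The components of degree $j$ of $\Re D$ and $\Im D$ are combinations of $r^{-n\pm\nu_j}$ and of $r^{-n\pm\mu_j}$ respectively. None of these exponents equals $\beta_0-\sigma=-n+\mu+\beta_0$. Hence $D=0$, a contradiction.

{\it Case $\rho_i$ bounded.} A subsequence of $D_i$ converges to a nonzero solution of $\Delta D+Q^{p-1}\cS D=0$ on $\R^d$, with
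$$|D|\leq\langle y\rangle^{\beta_0-\sigma},\qquad D(0)=0,\qquad\nabla\Re D(0)=0 .$$
By ODE uniqueness, the components of degree $0$ of $D$ and of degree $1$ of $\Re D$ vanish. For the remaining components, we have $\mu_j>\mu$ when $j\geq1$, and $\nu_j^2\geq\nu^2+2d=\mu^2+4+2\sigma$ when $j\geq2$, by \eqref{product}. So these numbers exceed $\mu+\beta_0$.

Since $Q<R$, the functions $r^{-n+\nu_j}$ and $r^{-n+\mu_j}$ are positive supersolutions of the corresponding ODEs. The ratio of a component to its supersolution tends to $0$ at infinity. It also tends to $0$ at the origin, where the component is $O(r^j)$. The maximum principle gives $D=0$, a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Cam} S. Campanato, Propriet\`a di una famiglia di spazi funzionali, Ann. Scuola Norm. Sup. Pisa 18 (1964), 137--160.

\bibitem{Col} C. Collot, Type II blow up manifolds for the energy supercritical semilinear wave equation, Mem. Amer. Math. Soc. 252 (2018).

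\bibitem{Gla} G. Glaeser, Racine carr\'ee d'une fonction diff\'erentiable, Ann. Inst. Fourier 13 (1963), 203--210.

\bibitem{GNW} C. Gui, W.-M. Ni, X. Wang, On the stability and instability of positive steady states of a semilinear heat equation in $\R^n$, Comm. Pure Appl. Math. 45 (1992), 1153--1181.

\bibitem{HV} M. A. Herrero, J. J. L. Vel\'azquez, Explosion de solutions d'\'equations paraboliques semilin\'eaires supercritiques, C. R. Acad. Sci. Paris 319 (1994), 141--145.

\bibitem{JKKK} U. Jeong, K. Kim, T. Kim, S. Kwon, Classification of single-bubble blow-up solutions for Calogero--Moser derivative nonlinear Schr\"odinger equation, arXiv:2601.07410.

\bibitem{KY} T. Kato, K. Yajima, Some examples of smooth operators and the associated smoothing effect, Rev. Math. Phys. 1 (1989), 481--496.

\bibitem{Li} X. Li, Slow blowup solutions for the focusing energy supercritical nonlinear Schr\"odinger equation, arXiv:2610.34448.

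\bibitem{MMR} Y. Martel, F. Merle, P. Rapha\"el, Blow up for the critical generalized Korteweg--de Vries equation. I: Dynamics near the soliton, Acta Math. 212 (2014), 59--140.

\bibitem{Mat} H. Matano, Blow-up in nonlinear heat equations with supercritical power nonlinearity, Contemp. Math. 446 (2007), 385--412.

\bibitem{MM} H. Matano, F. Merle, Classification of type I and type II behaviors for a supercritical nonlinear heat equation, J. Funct. Anal. 256 (2009), 992--1064.

\bibitem{MR} F. Merle, P. Rapha\"el, On a sharp lower bound on the blow-up rate for the $L^2$ critical nonlinear Schr\"odinger equation, J. Amer. Math. Soc. 19 (2006), 37--90.

\bibitem{MRR} F. Merle, P. Rapha\"el, I. Rodnianski, Type II blow up for the energy supercritical NLS, Camb. J. Math. 3 (2015), 439--617; arXiv:1407.1415.

\bibitem{Miz1} N. Mizoguchi, Type-II blowup for a semilinear heat equation, Adv. Differential Equations 9 (2004), 1279--1316.

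\bibitem{Miz2} N. Mizoguchi, Rate of type II blowup for a semilinear heat equation, Math. Ann. 339 (2007), 839--877.

\bibitem{Miz3} N. Mizoguchi, Blow-up rate of type II and the braid group theory, Trans. Amer. Math. Soc. 363 (2011), 1419--1443.

\bibitem{Nir} L. Nirenberg, On elliptic partial differential equations, Ann. Scuola Norm. Sup. Pisa 13 (1959), 115--162.

\bibitem{PV} B. Perthame, L. Vega, Morrey--Campanato estimates for Helmholtz equations, J. Funct. Anal. 164 (1999), 340--355.

\bibitem{Sim} L. Simon, Asymptotics for a class of non-linear evolution equations, with applications to geometric problems, Ann. of Math. 118 (1983), 525--571.

\end{thebibliography}

\end{document}
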